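# Secret sharing for every access structure with shares of size O(1.38ⁿ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every monotone access structure on $n$ parties has a perfect secret-sharing scheme for a one-bit secret with total share size $O(1.38^n)=O(2^{0.4647n})$. The best previous bound was $2^{0.496n+o(n)}\approx 1.41^n$, due to Nir (2026). We reduce secret sharing to a covering problem modulo 2 that does not depend on the access structure. We then construct small covers by the sample-and-extend method of approximate monotone local search, combined with a parity argument. The proof is self-contained.

## 1. Introduction

Let $f:2^{[n]}\to\{0,1\}$ be monotone with $f(\emptyset)=0$. A set $A$ is *authorized* if $f(A)=1$. A *perfect secret-sharing scheme* for $f$ is a randomized map from a bit $s$ to $n$ shares, one per party, with two properties:

- The shares of any authorized set determine $s$.
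- The shares of any unauthorized set have the same distribution for $s=0$ and $s=1$.

The *size* of the scheme is the total bit length of the shares. The size needed for the worst $f$ is a central open problem of information-theoretic cryptography. The known upper bounds have the form $2^{cn+o(n)}$.

| Work | $c$ |
|---|---|
| Ito, Saito, Nishizeki [10] | 1 |
| Liu, Vaikuntanathan [11] | 0.994 |
| Applebaum, Beimel, Farràs, Nir, Peter [1] | 0.892 |
| Applebaum, Beimel, Nir, Peter [2] | 0.637 |
| Applebaum, Nir [3] | 0.585 |
| Nir [13], optimal among linear schemes | 0.5 |
| Nir [13], nonlinear | 0.496 |
| **This paper** | **0.4647** |

**Theorem 1.** Every monotone access structure on $n$ parties has a perfect secret-sharing scheme of size $O(1.38^n)$. The implied constant is absolute.

Almost all access structures require size $2^{n/2-o(n)}$ in linear schemes over a fixed finite field (see [13]). Theorem 1 therefore increases the known worst-case advantage of nonlinear schemes from about $2^{0.004n}$ to about $2^{0.035n}$.

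We do not determine the optimal size. The known lower bounds for general schemes are polynomial [5, 15], and whether $2^{o(n)}$ is achievable remains open. The theorem concerns share size, not running time.

### Method and credit

Monotone local search [8] samples a subset of an unknown solution and then extends it. Esmer, Kulik, Marx, Neuen and Sharma [7] showed, for exponential-time approximation, that it is better to ask only for a prescribed *partial* overlap between the sample and the solution. The cost of sampling is then a Kullback–Leibler divergence, which is balanced against the cost of extension.

We apply this idea to coalitions. We repeatedly sample a small set of parties that has a biased overlap with the coalition, handle those parties cheaply, and recurse on the rest. Our sampling families are variants of the set-intersection families of [7].

Two further ingredients are new.

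1. **A scheme in which some parties are almost free** (Lemma 6). Suppose all coalitions under consideration meet a set $X$ in the same number of parties. Then $X$ can be added to Nir's linear scheme [13] at subexponential cost. The construction uses matching vectors [4, 9], following their use in private information retrieval [6] and conditional disclosure of secrets [12].

2. **Composition modulo 2** (Proposition 2). Schemes for restricted families of coalitions can be combined whenever each pair $A\subseteq T$ is covered an odd number of times. This lets us sample $X$ outside $T\setminus A$, a set that neither $A$ nor $T$ determines alone. For that step we use a linear-code covering, as in [14], and observe that its multiplicities are always odd.

Logarithms are to base 2, and $H$ is binary entropy. We use $0^0=1$ and $0\log0=0$.

## 2. Odd covers

Let $D$ be a finite set. A *nested pair* is a pair $(A,T)$ with $A\subseteq T\subseteq D$. A *rectangle* is a product $\mathcal A\times\mathcal T$ of two families of subsets of $D$.

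A *cell* $c$ consists of a nonempty rectangle $\mathcal A_c\times\mathcal T_c$ and disjoint sets $X,L,R\subseteq D$, such that all members of $\mathcal A_c\cup\mathcal T_c$ meet $X$ in the same number of elements. Its *support* is $X\cup L\cup R$. It is *full* if its support is $D$. Its *width* is

$$\omega(c)=\max\bigl(|\{A\cap L:A\in\mathcal A_c\}|,\ |\{T\cap R:T\in\mathcal T_c\}|\bigr).$$

An *odd cover* of a rectangle $Q$ is a finite list of cells, with rectangles contained in $Q$, such that every nested pair in $Q$ lies in an odd number of them. Its *cost* is the sum of the widths.

If $Q$ is partitioned into rectangles, then odd covers of the parts together form an odd cover of $Q$. A part with no nested pair needs no cells. Empty rectangles are always discarded.

Let $C(d)$ be the least cost of an odd cover of $2^D\times2^D$ by full cells, where $|D|=d$. The single cell with $L=D$ shows that $C(d)\le2^d$.

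**Proposition 2.** If $m\ge2$ and $n\le km$, every monotone access structure on $n$ parties has a perfect scheme of size at most
$$C(m)^k\cdot 2^{O(m+k\sqrt m\log m)}.$$

**Proposition 3.** $C(d)=O(1.37995^d)$.

**Proof of Theorem 1.** Take $m=\lceil n^{2/3}\rceil$ and $k=\lceil n/m\rceil$. The two propositions give size $1.37995^n\cdot2^{O(n^{2/3}\log n)}=O(1.38^n)$. ∎

## 3. From odd covers to schemes

We may assume $n=km$, by adding parties that $f$ ignores and later discarding their shares. Split the parties into blocks $B_1,\dots,B_k$ of size $m$, and write $A_i=A\cap B_i$. The *view* of a coalition is the collection of its shares.

To *hand* a vector to a nonempty set $S$ means to give the members of $S$ uniformly random vectors that sum to it. To hand it to $\emptyset$ means to give a copy to every party. A nonempty coalition containing $S$ recovers the vector. The pieces held by a coalition not containing $S$ are independent of it. Each invocation of a sharing procedure uses fresh randomness.

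### 3.1 Two tools

**Lemma 4.** Let $\mathbb F\in\{\mathbb F_2,\mathbb F_3\}$. For each $i$, let $\mathcal D_i\subseteq2^{B_i}$ and $\alpha_i:\mathcal D_i\to\mathbb F^h$. Call $A$ *admissible* if $A_i\in\mathcal D_i$ for all $i$, and then put
$$\alpha(A)=\alpha_1(A_1)\otimes\dots\otimes\alpha_k(A_k).$$
Any $\Phi\in(\mathbb F^h)^{\otimes k}$ can be randomly encoded into shares of total size $O(nk2^mh^k)$ so that:

(a) a nonempty coalition containing an admissible $A$ can compute $\langle\Phi,\alpha(A)\rangle$;

(b) the distribution of the view of any $T$ depends on $\Phi$ only through the values $\langle\Phi,\alpha(A)\rangle$ for admissible $A\subseteq T$.

**Proof.** Choose $\Phi_1,\dots,\Phi_k$ uniformly subject to $\sum_i\Phi_i=\Phi$. For each $i$ and each $S\in\mathcal D_i$, contract the $i$-th tensor factor of $\Phi_i$ with $\alpha_i(S)$, and hand the result to $S$. A coalition containing $A$ can compute every $\langle\Phi_i,\alpha(A)\rangle$, which proves (a).

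For (b), let $V_i$ be the span of $\{\alpha_i(S):S\in\mathcal D_i,\ S\subseteq T\}$. If $\Phi$ and $\Phi+\Delta$ give the same values in (b), then $\Delta$ belongs to
$$(V_1\otimes\dots\otimes V_k)^\perp=\sum_{i=1}^k\mathbb F^h\otimes\dots\otimes V_i^\perp\otimes\dots\otimes\mathbb F^h .$$
This identity follows by extending a basis of each $V_i$ and taking dual bases. Write $\Delta=\sum_i\Delta_i$ accordingly. The map $(\Phi_i)_i\mapsto(\Phi_i+\Delta_i)_i$ is a bijection from decompositions of $\Phi$ to decompositions of $\Phi+\Delta$. It preserves every vector handed to a subset of $T$. ∎

The next lemma is the standard matching-vector construction [4, 9] in tensor form. Fix sets $X_i\subseteq B_i$ and integers $\ell_i$, and let
$$\mathcal S=\{Z\subseteq X_1\cup\dots\cup X_k:\ |Z_i|=\ell_i\text{ for all }i\}.$$

**Lemma 5.** For $p\in\{2,3\}$ there are vectors $u_p(S),v_p(S)\in\mathbb F_p^{h_p}$, defined for the $\ell_i$-subsets $S$ of each $X_i$, with $h_p\le(m+1)^{3\sqrt m}$. Their products $u_p(Z)=\bigotimes_iu_p(Z_i)$ and $v_p(Z)=\bigotimes_iv_p(Z_i)$ satisfy the following for all $Z,Z'\in\mathcal S$:

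(a) $\langle u_p(Z),v_p(Z)\rangle=1$ for both $p$;

(b) if $Z\ne Z'$, then $\langle u_p(Z),v_p(Z')\rangle=0$ for at least one $p$;

(c) the first coordinate of $u_2(Z)$ is 1.

**Proof.** Let $q_p\le3\sqrt m$ be the least power of $p$ exceeding $\sqrt m$. Index coordinates by the sets $E\subseteq B_i$ with $|E|<q_p$, starting with $\emptyset$. Define
$$u_p(S)_E=\binom{q_p-1}{|E|}\mathbf 1[E\subseteq S],\qquad v_p(S)_E=\mathbf 1[E\cap S=\emptyset].$$
This gives (c). With $\delta=|S\setminus S'|$, Vandermonde's identity gives
$$\langle u_p(S),v_p(S')\rangle=\binom{\delta+q_p-1}{q_p-1}\pmod p .$$
By Lucas' theorem this is 1 if $q_p$ divides $\delta$, and 0 otherwise. The case $\delta=0$ gives (a).

If $Z\ne Z'$, some block has $1\le|Z_i\setminus Z_i'|\le m<q_2q_3$. This number is not divisible by both $q_2$ and $q_3$, which gives (b). ∎

### 3.2 A scheme for one product of cells

**Lemma 6.** For each $i$, let $c_i$ be a full cell on $B_i$. Put
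$$\mathcal A=\{A:A_i\in\mathcal A_{c_i}\ \forall i\},\qquad \mathcal T=\{T:T_i\in\mathcal T_{c_i}\ \forall i\}.$$
A bit $s$ can be shared with total size $\prod_i\omega(c_i)\cdot2^{O(m+k\sqrt m\log m)}$ so that every authorized $A\in\mathcal A$ recovers $s$, and the view of every unauthorized $T\in\mathcal T$ is independent of $s$.

**Proof.** Let $X,L,R$ be the unions of the corresponding sets of the cells. They partition $[n]$. Define $\mathcal S$ using the sets $X_i$ and their common intersection sizes $\ell_i$. Then every member of $\mathcal A\cup\mathcal T$ meets $X$ in a member of $\mathcal S$. Let
$$\mathcal L=\{A\cap L:A\in\mathcal A\},\qquad\mathcal R=\{T\cap R:T\in\mathcal T\}.$$
Both families have size at most $\prod_i\omega(c_i)$.

*Construction.* Choose independent keys $w_y\in(\mathbb F_2^{h_2})^{\otimes k}$ for $y\in\mathcal R\cup\{*\}$. They are uniform, except that the first coordinate of $w_*$ is $s$. For $Z\in\mathcal S$ and $x\in\mathcal L$, define the bit
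$$\gamma(Z,x)=\langle w_*,v_2(Z)\rangle+\sum_{y\in\mathcal R:\ f(Z\cup x\cup y)=0}\langle w_y,v_2(Z)\rangle\pmod2. \tag{1}$$
Regard this bit as an element of $\{0,1\}\subset\mathbb F_3$, and put
$$\Phi_x=\sum_{Z\in\mathcal S}\gamma(Z,x)\,v_3(Z).$$
The shares have three parts.

1. For every key, every $i$, and every $\ell_i$-subset $S$ of $X_i$, apply the quotient map $\mathbb F_2^{h_2}\to\mathbb F_2^{h_2}/\operatorname{span}(u_2(S))$ to the $i$-th tensor factor of the key. Hand the result to $S$.
2. For every $y\in\mathcal R$, give $w_y$ to each party in $R\setminus y$.
3. For every $x\in\mathcal L$, choose a uniform $\Psi_x\in(\mathbb F_3^{h_3})^{\otimes k}$ and hand it to $x$. Encode $\Phi_x-\Psi_x$ by Lemma 4, with admissible sets $\mathcal S$ and vectors $u_3$.

The total size is $O\bigl((|\mathcal L|+|\mathcal R|)\,nk2^m\max(h_2,h_3)^k\bigr)$, as required.

For $Z\in\mathcal S$, let $N(Z)$ be the set of $Z'\in\mathcal S\setminus\{Z\}$ with $\langle u_3(Z),v_3(Z')\rangle\ne0$. Lemma 5 gives
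$$\langle\Phi_x,u_3(Z)\rangle=\gamma(Z,x)+\sum_{Z'\in N(Z)}\gamma(Z',x)\langle u_3(Z),v_3(Z')\rangle, \tag{2}$$
$$\langle u_2(Z),v_2(Z')\rangle=0\quad\text{for all }Z'\in N(Z). \tag{3}$$

*Correctness.* Let $A\in\mathcal A$ be authorized, and put $Z=A\cap X$ and $x=A\cap L$.

The kernels of the $k$ maps in part 1 with $S=Z_i$ intersect in $\operatorname{span}(u_2(Z))$. So $A$ knows every key up to adding $u_2(Z)$. By (3), it can compute $\gamma(Z',x)$ for every $Z'\in N(Z)$. Part 3 gives it the left side of (2), so it obtains $\gamma(Z,x)$.

If $f(Z\cup x\cup y)=0$, then monotonicity gives $A\cap R\not\subseteq y$, so $A$ has $w_y$ from part 2. By (1), it therefore obtains $\langle w_*,v_2(Z)\rangle$. Since $\langle u_2(Z),v_2(Z)\rangle=1$, this value distinguishes the two candidates for $w_*$. Hence $A$ learns $s$.

*Privacy.* Let $T\in\mathcal T$ be unauthorized, and put $Z=T\cap X$ and $y_0=T\cap R$. Add $u_2(Z)$ to both $w_*$ and $w_{y_0}$. By Lemma 5(c), this is a bijection between the key choices for $s=0$ and those for $s=1$. Given the keys, the three parts are independent, as are the encodings for different $x$. So it suffices to check that the bijection preserves the distribution of $T$'s view of each.

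In part 1, the only $\ell_i$-subset of $X_i$ contained in $T$ is $Z_i$. Its quotient map annihilates $u_2(Z)$.

In part 2, $T$ receives neither of the changed keys.

In part 3, suppose first that $x\not\subseteq T$. Then $T$'s pieces of $\Psi_x$ are independent of $\Psi_x$, and $\Phi_x-\Psi_x$ is uniform. So the distribution of the view does not depend on $\Phi_x$.

Suppose now that $x\subseteq T$. The only member of $\mathcal S$ inside $T$ is $Z$. By Lemma 4(b), the distribution of the view depends on $\Phi_x$ only through (2). By (3), the bits $\gamma(Z',x)$ for $Z'\in N(Z)$ do not change. Also $Z\cup x\cup y_0\subseteq T$ is unauthorized, so exactly two terms of (1) flip, namely those for $*$ and $y_0$. Thus $\gamma(Z,x)$ does not change, and neither does (2). ∎

### 3.3 Proof of Proposition 2

On each block $B_i$, take an odd cover $K_i$ by full cells, a copy of one fixed cover of cost $C(m)$. For $\kappa\in K_1\times\dots\times K_k$, let $\mathcal A_\kappa$ and $\mathcal T_\kappa$ be the product families of Lemma 6.

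Choose independent uniform bits $s_\kappa$, and share each by Lemma 6 for the tuple $\kappa$. The products of the widths sum to $C(m)^k$, so these shares are within the claimed bound.

For $S\subseteq B_i$, define $\alpha_i(S)\in\mathbb F_2^{K_i\cup\{*\}}$ to have entry 1 at $*$ and entry $\mathbf 1[S\in\mathcal A_c]$ at each $c\in K_i$. Let $\Phi$ be the tensor with entry $s$ at $(*,\dots,*)$, entry $s_\kappa$ at each $\kappa$, and zeros elsewhere. Encode $\Phi$ by Lemma 4, with all sets admissible. Since $|K_i|+1\le2C(m)$, these shares are also within the bound. We have
$$\langle\Phi,\alpha(A)\rangle=s+\sum_{\kappa:\ A\in\mathcal A_\kappa}s_\kappa. \tag{4}$$

An authorized $A$ learns (4) and every $s_\kappa$ appearing in it. So it learns $s$.

Now let $T$ be unauthorized. Flip $s$, and flip every $s_\kappa$ with $T\in\mathcal T_\kappa$. This is a bijection between the choices of $(s_\kappa)_\kappa$ for the two secrets. By Lemma 6, the distribution of $T$'s shares of each $s_\kappa$ is unchanged.

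For any $A\subseteq T$, the number of flipped terms in the sum in (4) is
$$\prod_{i=1}^k\bigl|\{c\in K_i:(A_i,T_i)\in\mathcal A_c\times\mathcal T_c\}\bigr|,$$
which is odd. As $s$ also flips, (4) is unchanged. By Lemma 4(b), so is the distribution of $T$'s shares of $\Phi$.

Given $s$ and the bits $s_\kappa$, all these encodings are independent. Hence $T$'s whole view has the same distribution for both secrets. ∎

## 4. Constructing odd covers by sampling

Let $|D|=d$ be large and put $j=\lfloor d^{2/3}\rfloor$. Then $j^2/d$, $d/j$ and $\sqrt j$ are all $O(d^{1/3})$. Write $F\lesssim G$ for
$$F\le G\cdot2^{O(d^{1/3}\log d)},$$
with an absolute implied constant. Call a cell *short* if its support has size between $j-4-4j^2/d$ and $j$.

For $0\le a\le b\le d$, let $Q_{a,b}=\binom Da\times\binom Db$, and call $z=(b-a)/d$ its *gap*. We give two odd covers of $Q_{a,b}$ by short cells. The first is cheap when the gap is large, and the second when it is small.

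### 4.1 Large gap: samples with partial overlap

For $p\in[0,1]$, define
$$\chi(p)=p^2+(1-p)^2,\qquad p^*=\frac{p^2}{\chi(p)},\qquad\eta(p)=H(p^*),\qquad\rho(p)=-\tfrac12\log\chi(p).$$
We will ask that a set of density $p$ have density $p^*$ in the sample. Substituting $p=\sqrt{p^*\chi(p)}$ and $1-p=\sqrt{(1-p^*)\chi(p)}$ into the Kullback–Leibler divergence gives
$$\mathrm{KL}(p^*\|p)=\rho(p)-\eta(p)/2. \tag{5}$$

**Lemma 7.** Let $p=a/d$, and let $t\in[0,j]$ be real. There are integers $i\in[t-2,t]$ and $i_1$ with $\binom i{i_1}\lesssim2^{t\eta(p)}$, and a family $\mathcal F\subseteq\binom Di$ with
$$|\mathcal F|\lesssim2^{t(\rho(p)-\eta(p)/2)},$$
such that the following holds. For all $S,E\subseteq D$ with $|S|=a$ and $|E|\le j$, some $J\in\mathcal F$ satisfies $|J\cap S|=i_1$ and $|J\cap E|\le4j^2/d$.

**Proof.** Put $i_1=\lfloor tp^*\rfloor$, $i_0=\lfloor t(1-p^*)\rfloor$ and $i=i_0+i_1$. The entropy estimate for binomial coefficients gives $\log\binom i{i_1}=t\eta(p)\pm O(\log d)$.

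Since $\chi(p)\ge1/2$, we have $p^*\le2p$ and $1-p^*\le2(1-p)$. Hence
$$i_1\le(2j/d)\,a,\qquad i_0\le(2j/d)(d-a). \tag{6}$$
Let $P$ be the probability that a uniform $i$-set $J$ has $|J\cap S|=i_1$. By (6),
$$P=\frac{\binom a{i_1}\binom{d-a}{i_0}}{\binom di}\ \ge\ \binom i{i_1}p^{i_1}(1-p)^{i_0}(1-2j/d)^j .$$
Therefore $1/P\lesssim2^{t\,\mathrm{KL}(p^*\|p)}$.

Conditioned on this event, each element lies in $J$ with probability at most $2j/d$, again by (6). By Markov's inequality, $|J\cap E|\le4j^2/d$ with conditional probability at least $1/2$.

Take $\lceil4d/P\rceil$ independent samples. A fixed pair $(S,E)$ is served by none of them with probability at most $e^{-2d}$. There are at most $4^d$ pairs, so a suitable family exists. Its size is bounded using (5). ∎

**Lemma 8.** $Q_{a,b}$ has an odd cover by short cells of cost
$$\lesssim\left(\frac2{1+z^2}\right)^{j/2}.$$

**Proof.** Let $p_1=a/d$ and $p_2=1-b/d$ be the densities of $A$ and $D\setminus T$. Write $\eta_r=\eta(p_r)$ and $\rho_r=\rho(p_r)$. Choose $t_1,t_2\ge0$ with
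$$t_1+t_2=j,\qquad t_1\eta_1=t_2\eta_2,$$
taking $t_1=t_2$ if $\eta_1=\eta_2=0$. Let $\mathcal F_r$ be the family of Lemma 7 for $(p_r,t_r)$.

For each $A$, fix a set $L(A)\in\mathcal F_1$ serving $(S,E)=(A,\emptyset)$. For each $T$ and each $L\in\mathcal F_1$, fix a set $J(T,L)\in\mathcal F_2$ serving $(S,E)=(D\setminus T,L)$. The rectangles
$$\{A:L(A)=L\}\times\{T:J(T,L)=J\},\qquad(L,J)\in\mathcal F_1\times\mathcal F_2,$$
partition $Q_{a,b}$. Make each nonempty one a cell with $X=\emptyset$, the given $L$, and $R=J\setminus L$. These cells are short.

Within a cell, $|A\cap L|$ and $|J\setminus T|$ take the values prescribed by Lemma 7. So the width is $\lesssim2^{t_1\eta_1}=2^{t_2\eta_2}$. Multiplying by $|\mathcal F_1||\mathcal F_2|$, the cost is $\lesssim2^{t_1\rho_1+t_2\rho_2}$.

Both $\eta(p)$ and $\rho(p)$ are strictly decreasing functions of $|p-1/2|$. Hence $(t_1-t_2)(\rho_1-\rho_2)\le0$, and
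$$t_1\rho_1+t_2\rho_2\le\tfrac j2(\rho_1+\rho_2)=-\tfrac j4\log\bigl(\chi(p_1)\chi(p_2)\bigr).$$
Since $p_1+p_2=1-z$, we can write $1-2p_1=z+\varepsilon$ and $1-2p_2=z-\varepsilon$. Then
$$
\begin{aligned}
4\chi(p_1)\chi(p_2)&=\bigl(1+(z+\varepsilon)^2\bigr)\bigl(1+(z-\varepsilon)^2\bigr)\\
&=(1+z^2)^2+\varepsilon^2(2-2z^2+\varepsilon^2)\ \ge\ (1+z^2)^2 .
\end{aligned}
$$
The bound follows. ∎

### 4.2 Small gap: samples that avoid $T\setminus A$

Fix the constants $\nu=0.82$ and $\beta=\sqrt{\nu^2+\nu^{-2}}$. We first show, by cut-and-choose, how to divide a set between $L$ and $R$.

**Lemma 9.** Let $W\subseteq D$ with $|W|\le j$. Let $Q$ be a rectangle throughout which $|A\cap W|=a'$ and $|T\cap W|=a'+g$. Then $Q$ can be partitioned into $\lesssim1$ rectangles, each equipped with a partition $W=L\sqcup R$. In each rectangle, the number of possible sets $A\cap L$ and the number of possible sets $T\cap R$ are both $\lesssim\beta^{|W|}\nu^g$.

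**Proof.** The case $W=\emptyset$ is trivial. Otherwise, for $J\subseteq W$ and $S\subseteq D$, define the additive weight
$$\mu_S(J)=|J|\log(1+\nu^4)+|J\cap S|\log(\nu^{-4}).$$
By the binomial theorem, $\sum_{S\subseteq J}2^{-\mu_S(J)}=1$. So for every $\mu$,
$$|\{S\subseteq J:\mu_S(J)\le\mu\}|\le2^\mu. \tag{7}$$
The totals $\mu_1=\mu_A(W)$ and $\mu_2=\mu_{D\setminus T}(W)$ are positive, are $O(j)$, and are constant on $Q$. They satisfy
$$2^{(\mu_1+\mu_2)/4}=(1+\nu^4)^{|W|/2}\,\nu^{-(|W|-g)}=\beta^{|W|}\nu^g. \tag{8}$$

Order $W$ and put $q=\lceil\sqrt j\rceil$. For each $A$, cut $W$ into $q$ intervals, possibly empty, each of $\mu_A$-weight at most $\mu_1/q+O(1)$. This is possible because each element has weight $O(1)$.

Given these intervals and $T$, select the $\lfloor q\mu_1/(\mu_1+\mu_2)\rfloor$ intervals of least $\mu_{D\setminus T}$-weight, breaking ties by position. Let $R$ be their union, and let $L=W\setminus R$. Then
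$$\mu_{D\setminus T}(R)\le\frac{\mu_1\mu_2}{\mu_1+\mu_2},\qquad\mu_A(L)\le\frac{\mu_1\mu_2}{\mu_1+\mu_2}+O(\sqrt j).$$

The cuts depend only on $A$. The selection depends only on the cuts and $T$. So fixing both partitions $Q$ into at most $(j+1)^q2^q\lesssim1$ rectangles. Finally, $\mu_1\mu_2/(\mu_1+\mu_2)\le(\mu_1+\mu_2)/4$, so (7) and (8) give the claim. ∎

**Lemma 10.** $Q_{a,b}$ has an odd cover by short cells of cost
$$\lesssim\left(\frac{1+\beta}2\,(2\nu)^z\right)^j.$$

**Proof.** Fix $r=\lfloor d/j\rfloor$ disjoint $j$-subsets of $D$. Partition $Q_{a,b}$ according to the intersection sizes of $A$ and of $T$ with each of them. This gives at most $(j+1)^{2r}\lesssim1$ rectangles. It suffices to cover one such rectangle $Q$ that contains a nested pair.

By averaging, one of the fixed $j$-sets, say $M$, satisfies
$$0\le g:=|T\cap M|-|A\cap M|\le zd/r=zj+O(j^2/d).$$
The number $g$ is constant on $Q$.

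Assign a vector $\lambda_e\in\mathbb F_2^{g+1}$ to each $e\in M$. For each nonzero $\tau\in\mathbb F_2^{g+1}$, put
$$W_\tau=\{e\in M:\langle\lambda_e,\tau\rangle=0\},\qquad X_\tau=M\setminus W_\tau .$$
If the $\lambda_e$ are independent and uniform, each $W_\tau$ is a uniform subset of $M$. By averaging, we can therefore fix the $\lambda_e$ so that
$$\sum_{\tau\ne0}\beta^{|W_\tau|}\le2^{g+1}\left(\frac{1+\beta}2\right)^j. \tag{9}$$
For $\tau\ne0$ and $0\le\ell\le j$, define the rectangle
$$Q^{\tau,\ell}=\{(A,T)\in Q:\ |A\cap X_\tau|=\ell=|T\cap X_\tau|\}.$$

Consider a nested pair in $Q$, and let $G=(T\setminus A)\cap M$, so that $|G|=g$. For a given $\tau$, the pair lies in exactly one $Q^{\tau,\ell}$ if $G\subseteq W_\tau$, and in none otherwise.

The condition $G\subseteq W_\tau$ consists of $g$ homogeneous linear equations in $g+1$ unknowns. Its solution space has dimension $\delta\ge1$, so it has $2^\delta-1$ nonzero solutions. Thus every nested pair in $Q$ lies in an odd number of the rectangles $Q^{\tau,\ell}$.

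On $Q^{\tau,\ell}$, the numbers $|A\cap W_\tau|$ and $|T\cap W_\tau|$ are constant and differ by $g$. Partition this rectangle by Lemma 9 with $W=W_\tau$, and make each part a cell with $X=X_\tau$. The resulting cells have support $M$ and form an odd cover of $Q$. By (9), its cost is
$$\lesssim\ \nu^g\sum_{\tau\ne0}\beta^{|W_\tau|}\ \le\ 2\,(2\nu)^g\left(\frac{1+\beta}2\right)^j .$$
Since $2\nu>1$ and $g\le zj+O(d^{1/3})$, the lemma follows. ∎

### 4.3 Proof of Proposition 3

Put $\theta=1.3799$ and $\theta_1=1.37995$.

If $z\ge0.2245$, use Lemma 8. In this range,
$$\frac2{1+z^2}\le\frac2{1.05040025}<1.9041<\theta^2 .$$

If $z<0.2245$, use Lemma 10. We have $\beta<1.4696$ and $1.64^{0.2245}<1.1175$, so
$$\frac{1+\beta}2(2\nu)^z<1.2348\cdot1.1175=1.379889<\theta .$$

There are at most $(d+1)^2$ pairs $(a,b)$, and those with $a>b$ contain no nested pair. Hence $2^D\times2^D$ has an odd cover $K$ by short cells of cost $\lesssim\theta^j$.

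Let $j_0=j-4-4j^2/d$. Since $d^{1/3}\log d=o(j)$, there is a constant $d_0$ such that, for all $d\ge d_0$, we have $j_0>0$ and the cost of $K$ is at most $\theta_1^{j_0}$.

It remains to extend the short cells to full ones. For each $c\in K$, with sets $X,L,R$, let $D'$ be the complement of its support. Take an odd cover of $2^{D'}\times2^{D'}$ by full cells, of cost $C(|D'|)$. For each cell $c'$ of this cover, with sets $X',L',R'$, form the rectangle
$$\{A\in\mathcal A_c:A\cap D'\in\mathcal A_{c'}\}\times\{T\in\mathcal T_c:T\cap D'\in\mathcal T_{c'}\},$$
with sets $X\cup X'$, $L\cup L'$ and $R\cup R'$. If the rectangle is nonempty, this is a full cell of width at most $\omega(c)\omega(c')$.

A nested pair lies in an odd number of cells $c$. For each of them, its restriction to $D'$ lies in an odd number of cells $c'$. So the new cells form an odd cover, and for $d\ge d_0$,
$$C(d)\le\theta_1^{j_0}\max_{0\le d'\le d-j_0}C(d').$$
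For $d<d_0$ we have $C(d)\le2^{d_0}$. By induction, $C(d)\le2^{d_0}\theta_1^d$ for all $d$. This proves Proposition 3 and completes the proof of Theorem 1. ∎
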